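\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\hd}{\hat d}

\begin{document}

\title[Outlying coordinates in Coulomb ensembles]{Outlying coordinates in
three-dimensional Coulomb ensembles: the Poisson--Boltzmann law at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{82B21, 60F05, 31B15, 35J61}
\keywords{Coulomb gas, outliers, electric double layer, boundary blow-up}

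\begin{abstract}
We consider $n$ Coulomb charges in a compact subset of $\RR^3$ in the degenerate case
where the rate function for an outlying coordinate vanishes on an open set $\Omega$.
Examples are charges in a container, counter-ions at a charged wall, and a jellium with
a cavity. For every inverse temperature $\beta$ we prove that the density of coordinates
in $\Omega$ is asymptotic to $e^u$, where $\Delta u=\beta e^u$ in $\Omega$ and
$u=+\infty$ on $\partial\Omega$, and we find the next term. In the thermodynamic limit
the density at distance $d$ from the boundary is
$2/(\beta d^2)-(\log d)/(4\pi d^3)+O(d^{-3})$. This proves that the Gouy--Chapman tail
persists at arbitrarily strong coupling, as predicted by Shklovskii. We also prove a
central limit theorem and local Poisson statistics for the outlying coordinates.
\end{abstract}

\maketitle

\section{introduction}

Let $K$ be a compact subset of $\RR^3$, let $Q$ be continuous on $K$, and let $\beta>0$.
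With $g(x)=1/(4\pi|x|)$, the Coulomb ensemble on $K^n$ is the probability measure
\begin{equation}\label{i1}
Prob_n=\frac1{Z_n}\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_jQ(x_j)\Big)\,
dx_1\cdots dx_n .
\end{equation}
Its one-point density $\rho$ is $n$ times the density of the law of $x_1$. The planar
analogues, with a logarithmic kernel, are the $\beta$ ensembles.

Nearly all coordinates lie close to the support of the equilibrium measure. For planar
ensembles Bloom \cite{Bl}, extending work of Borot and Guionnet \cite{BG}, proved a large
deviation principle for a single coordinate. The rate function is the gap between $Q$ and
its extremal function, and it is assumed to be positive off the support. Ameur \cite{Am}
and Thoma \cite{Th} have since confined the coordinates to a thin neighbourhood of the
support when the gap grows quadratically.

We study the opposite case, in which the gap vanishes on an open set $\Omega$ that carries
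no equilibrium mass. This already happens when $K$ is a ball and $Q=0$. Large deviations
then say nothing about the coordinates in $\Omega$. In the plane, at the determinantal
value $\beta=2$, they converge to the Bergman point process of $\Omega$ if $\Omega$ is
simply connected and regular enough (\cite{SY}, \cite{BGNW}). In three dimensions no
temperature is known to be exactly solvable.

The three-dimensional problem is that of the electric double layer. Gouy \cite{Go} and
Chapman \cite{Cp} solved the mean field, or Poisson--Boltzmann, equation for ions near an
oppositely charged wall. Their density decays like $2/(\beta d^2)$ at distance $d$, whatever
the charge of the wall. Mean field theory is an approximation for small $\beta$. For large
$\beta$ almost all ions form a strongly correlated layer on the wall, and there the
approximation fails \cite{MN}. Shklovskii \cite{Sh} predicted that the tail
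$2/(\beta d^2)$ nevertheless reappears, beyond a distance exponentially large in $\beta$;
see also \cite{BAO}. The corresponding statement in the plane is believed to be false at
low temperature \cite{ST}. We know of no earlier proof of the prediction at any fixed
$\beta$. The rigorous derivations of mean field and Debye--H\"uckel theory in \cite{BF},
\cite{Kn} need weak coupling, and the local laws and fluctuation theorems of \cite{AS},
\cite{Se} concern the bulk of the support.

We use units in which neighbouring coordinates in the support are a distance of order one
apart. Write $U^\nu=g*\nu$ and let $dS$ denote surface measure.

\begin{hypothesis}\label{hyp}
Fix $A\ge1$ and a bounded domain $\Omega_1\subset\RR^3$ with $C^\infty$ boundary, and let
$\Omega=L\Omega_1$. The field is $Q=-U^\nu$, where $\nu$ has total mass $n$ and is of one of
the following two types, with $\sigma$ measurable and $A^{-1}\le\sigma\le A$.
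\begin{enumerate}
\item[(W)] (Wall) $K=\overline\Omega$ and $\nu=\sigma\,dS$ on $\partial\Omega$.
\item[(C)] (Cavity) $K=LK_1$, where $K_1$ is the closure of a fixed smooth bounded domain
containing $\overline\Omega_1$, and $\nu=\sigma\,dx$ on $K\setminus\Omega$.
\end{enumerate}
\end{hypothesis}

Thus $n\asymp L^2$ in case (W) and $n\asymp L^3$ in case (C). When $\RR^3\setminus K$ is
connected, (W) includes $Q=0$: take for $\nu/n$ the equilibrium measure of $K$, so that $Q$
is constant on $K$.

Let $d(x)$ be the distance from $x$ to $\RR^3\setminus\Omega$, and let $u$ be the solution of
\begin{equation}\label{i2}
\Delta u=\beta e^u\ \text{ in }\Omega,\qquad u(x)\to+\infty\ \text{ as }x\to\partial\Omega ,
\end{equation}
which exists and is unique \cite{LM}. Let $h$ be the solution of $\Delta h=\beta e^uh$ in
$\Omega$ for which $h-1/d$ is bounded (see section 2).

Our main result is Theorem \ref{main}. For every $\beta>0$, uniformly in $L$, $\sigma$ and
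$d(x)>2$,
\begin{equation}\label{i3}
\rho(x)=e^{u(x)}\Big(1-\frac{\beta}{8\pi}\,h(x)\log d(x)+O\Big(\frac1{d(x)}\Big)\Big).
\end{equation}
In particular, for $2<d\le\sqrt L$,
\begin{equation}\label{i4}
\rho=\frac{2}{\beta d^2}-\frac{\log d}{4\pi d^3}+O(d^{-3}).
\end{equation}
Both terms of (\ref{i3}) depend only on $\beta$ and the shape of $\Omega$. The error has the
size of the change caused by moving the boundary by one unit. The logarithmic term is a
correlation effect, of the kind produced by the formal weak coupling expansion of Netz and
Orland \cite{NO}. It is valid here at all couplings. The constant in the error is at most
exponential in $\beta$ (Remark \ref{rem}), in agreement with \cite{Sh}.

A macroscopic region inside $\Omega$ therefore contains of order $L$ coordinates.
Theorem \ref{clt} shows that their linear statistics have Gaussian fluctuations of order
$\sqrt L$, with the Debye--H\"uckel covariance. Theorem \ref{poisson} gives the asymptotics of
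all correlation functions.

The proof has three steps. As in \cite{Bl}, we regard the density (\ref{i1}) as a function of
one coordinate and use a Bernstein--Markov inequality; ours holds with a constant independent
of $n$. Next, a maximum principle bounds all positive and negative moments of the smoothed
conditional density. It combines the differential inequality for $\rho$ of \cite{Th} with the
barriers of Keller and Osserman (\cite{Ke}, \cite{Os}). The negative moments show that the
layer on the boundary cannot capture all the charges, and they require no knowledge of its
structure. Finally, the logarithm of the conditional density solves (\ref{i2}) up to a noise,
which we estimate by Chatterjee's method of exchangeable pairs \cite{Ch}, and the equation
forgets the boundary values.

Throughout, $L$ is large, and $C,c$ are positive constants that can change at each occurrence.
They may depend on $\beta,A,\Omega_1,K_1$ and on exponents such as $k,p,\gamma,\epsilon$, but
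not on $L$, $\sigma$ or any point. Constants written $C_0$ are also independent of $\beta$.
We write $\EE$ for expectation, $\|\cdot\|_p$ for the norm of $L^p(Prob_n)$,
$g_y=g(\cdot-y)$ and $\bar g=\min(g,1)$.

\section{potential-theoretic estimates}

Put
$$V=\beta e^u,\qquad H=-\Delta+V,\qquad D=\{x:d(x)>2\}.$$
Since $\Delta\log V=V$, nothing in this section depends on $\beta$.

Let $\hd=L\hd_1(\cdot/L)$, where $\hd_1\in C^\infty(\overline\Omega_1)$ is positive in $\Omega_1$
and equals the distance to $\partial\Omega_1$ near $\partial\Omega_1$. Then $\hd\asymp d$ and
$$\hd=d\,(1+O(d/L)),\qquad|\nabla\hd|^2=1+O(d/L),\qquad\Delta\hd=O(1/L).$$
Let $\tau$ solve $-\Delta\tau=1/L$ in $\Omega$ with zero boundary values. By scaling and Hopf's
lemma,
\begin{equation}\label{tors}
\tau\asymp d,\qquad|\nabla\tau|\le C,\qquad|\nabla\tau|^2+\tau/L\ge c .
\end{equation}

\begin{lemma}\label{V}
In $\Omega$ we have $V\asymp d^{-2}$ and $V=2d^{-2}(1+O(d/L))$.
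\end{lemma}

\begin{proof}
By scaling we may take $L=1$. Let $v_\pm=\log(2/\hd^2)\pm M\tau$. Then
$$\pm(e^{v_\pm}-\Delta v_\pm)\ge2\hd^{-2}|e^{\pm M\tau}-1|+M-C/\hd
\ge c\min(M/\hd,\hd^{-2})+M-C/\hd ,$$
which is positive for $M$ large. Solving Dirichlet problems on an exhaustion of $\Omega$ gives a
solution of $\Delta v=e^v$ with $v_-\le v\le v_+$. By uniqueness $v=\log V$.
\end{proof}

It follows that, for each real $\gamma$,
\begin{equation}\label{bar}
H\hd^{-\gamma}=\big(2-\gamma(\gamma+1)\big)\hd^{-\gamma-2}+O(\hd^{-\gamma-1}/L).
\end{equation}
For $M$ large, $\hd^{-1}+M/L$ is thus a supersolution of $H$ and $\hd^{-1}-M/L$ is a
subsolution. Between them lies a solution $h$. It is the only one with $h-1/d$ bounded, because
a bounded solution is dominated by every positive multiple of the supersolution. Since
$\Delta(h-\hd^{-1})=O(d^{-2}/L)$, the interior gradient estimate gives
\begin{equation}\label{h}
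h=\hd^{-1}+O(1/L),\qquad\nabla h=\nabla\hd^{-1}+O(d^{-1}/L).
\end{equation}

Let $\cG(x,y)$ be the Dirichlet Green function of $H$ in $D$, extended by zero, and let
$\cG[f]=\int\cG(\cdot,y)f(y)\,dy$. Let $\cP[f]$ be the solution of $Hv=0$ in $D$ with boundary
values $f$. Both operators preserve positivity. By the maximum principle,
\begin{equation}\label{mp}
0\le\cG(x,y)\le g(x-y),\qquad\cG[Vv]\le v\quad\text{for superharmonic }v\ge0 .
\end{equation}

\begin{lemma}\label{green}
The following estimates hold in $D$.
\begin{enumerate}
\item[(a)] $\cP[1]\le C/d$, and $\cG[Vd^{-\gamma}]\le Cd^{-\min(\gamma,1)}$ for $\gamma\ge0$,
$\gamma\ne1$.
\item[(b)] $\cG[V/d]=\frac23h\log d+O(1/d)$.
\item[(c)] $\cG[Vd^{-\gamma}g_x](x)\le Cd(x)^{-1-\gamma}$ for $0\le\gamma<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compare $\cP[1]$ with a multiple of $\hd^{-1}+M/L$. The case $\gamma=0$ is contained in
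(\ref{mp}). Take $v=\hd^{-\gamma}+ML^{-\gamma}$ if $0<\gamma<1$, and
$v=\hd^{-1}-\hd^{-\gamma}+M/L$ if $\gamma>1$. For $M$ large, $v\ge0$ and, by (\ref{bar}),
$Hv\ge cVd^{-\gamma}$ in $D$. Hence $\cG[Vd^{-\gamma}]\le Cv$.

(b) By (\ref{h}) and Lemma \ref{V},
$$H(h\log\hd)=-2\nabla h\cdot\nabla\log\hd-h\,\Delta\log\hd
=3\hd^{-3}+O(d^{-2}/L)=\frac{3V}{2d}+O(V/L).$$
Since $h\log\hd$ is bounded on $\partial D$, the claim follows from (a).

(c) On $B(x,d(x)/2)$ we have $d\asymp d(x)$, and we use $\cG\le g$. Outside this ball
$g_x\le C/d(x)$, and we use (a).
\end{proof}

The next lemma supplies the constant in the second term of (\ref{i3}).

\begin{lemma}\label{self}
For $x\in D$ and $d=d(x)$,
$$\cG[Vg_x](x)=\frac3{8\pi d}+O\big(d^{-3/2}+d^{-3/4}L^{-1/4}\big).$$
\end{lemma}

\begin{proof}
Let $\eta=d^{-1/2}+(d/L)^{1/4}$. By Lemma \ref{green}(c) we may assume that $\eta$ is small. In
$D$ we have
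\begin{equation}\label{res}
g_x-\cG(x,\cdot)=\cG[Vg_x]+\cP[g_x],\qquad 0\le\cP[g_x](x)\le Cd^{-2}.
\end{equation}
Take the tangent plane at the point of $\partial\Omega$ nearest to $x$. Let $\ell(y)$ be the
signed distance to it, so $\ell(x)=d$, and let $x^*$ be the mirror image of $x$. The Green
function of $-\Delta+2\ell^{-2}$ in $\{\ell>0\}$ with pole $x$ is
$$\cG^0(y)=g_x(y)\frac{(1-q)^2}{1+q},\qquad q=\frac{|y-x|}{|y-x^*|}.$$
(This is $(d\ell)^{-1/2}$ times the Green function $e^{-3s/2}/(4\pi\sinh s)$ of
$-\Delta_{\mathbb H^3}+5/4$, where $s$ is the hyperbolic distance.) In particular
$g_x-\cG^0$ takes the value $3/(8\pi d)$ at $x$.

We compare the two Green functions in $E=\{y:\ell(y)>\eta d,\ |y-x|<d/\eta\}$. There
$|d(y)-\ell(y)|\le Cd^2/(\eta^2L)\le C\eta^2d$. Hence $E\subset D$ and
$V=2\ell^{-2}(1+O(\eta))$ in $E$, so that
$$|H(\cG(x,\cdot)-\cG^0)|\le C\eta Vg_x\quad\text{in }E.$$
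On $\partial E$ both functions are $O(\eta/d)$. On the spherical part this holds because they are
at most $g_x$. On the flat part it holds for $\cG^0$ by the formula. For $\cG(x,\cdot)$, let $y_0$ be
the point of $\partial\Omega$ nearest to a point $y$ of the flat part. In $B(y_0,d/2)$ the function
$\cG(x,\cdot)$ is subharmonic, is at most $C/d$, and vanishes on an exterior ball of radius $d$
tangent at $y_0$. The usual harmonic barrier gives $\cG(x,y)\le Cd(y)/d^2\le C\eta/d$.

By the maximum principle and Lemma \ref{green}(c), the value of $\cG(x,\cdot)-\cG^0$ at $x$ is
$O(\eta/d)$. Now use (\ref{res}).
\end{proof}

\section{Bernstein--Markov inequalities}

From now on Hypothesis \ref{hyp} is in force. Put $r=1+d$, so that $r=1$ outside $\Omega$.
Integrating over surfaces parallel to $\partial\Omega$, we find in both cases
\begin{equation}\label{mass}
\int_Kr^{-2}\le Cn,\qquad\sup_x\int_Kg_x\,r^{-2}\le Cn/L .
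\end{equation}
The role of weighted polynomials is played by the functions $e^\psi$, where
\begin{equation}\label{psi}
\psi=\beta(U^\nu-g_{y_1}-\cdots-g_{y_m}),\qquad m\le n,\quad y_i\in K .
\end{equation}
Each $-g_{y_i}$ is subharmonic and $\int_{B(x,2)}g_x\,d\nu\le C_0$ for all $x$. So for any radial
probability density $\chi$ supported in $B(0,2)$,
\begin{equation}\label{sub}
\psi\le\chi*\psi+C_0\beta .
\end{equation}

\begin{lemma}\label{BM}
For $\psi$ as in (\ref{psi}) and any $y\in\RR^3$,
$$\sup_{\RR^3}e^\psi+\int_Ke^\psi\le C\int_Ke^{\psi-\beta g_y}.$$
\end{lemma}

\begin{proof}
The function $\psi$ is upper semicontinuous, is harmonic off $K$, tends to $0$ at infinity, and has
nonnegative means over large spheres. So it attains its supremum $M$ at some $x_0\in K$. By
(\ref{sub}), $\int_{B(x_0,1)}(M-\psi)\le C_0\beta$. For large $L$ the set
$K\cap B(x_0,1)\setminus B(y,1/10)$ has volume at least $1$, and $g_y\le1$ on it. Jensen's
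inequality on this set gives $e^M\le C\int_Ke^{\psi-\beta g_y}$. Finally, splitting $K$ along
$\partial B(y,1/10)$ gives $\int_Ke^\psi\le e^M+e^\beta\int_Ke^{\psi-\beta g_y}$.
\end{proof}

Fix a smooth radial probability density $\chi$ supported in $B(0,1)$. For
$X=(x_1,\dots,x_n)\in K^n$ and $I\subset\{1,\dots,n\}$ define on $\RR^3$
$$\psi_I=\beta\Big(U^\nu-\sum_{j\notin I}g_{x_j}\Big),\qquad W_I=\int_Ke^{\psi_I},\qquad
\lambda_I=\frac{n\,e^{\psi_I}}{W_I}.$$
We omit $I$ when it is empty and write $j$ for $\{j\}$. Then $\lambda_j/n$ is, on $K$, the
conditional density of $x_j$ given the other coordinates. With $\mu=\sum_j\delta_{x_j}$,
\begin{equation}\label{poi}
\Delta\log\lambda=\beta(\mu-\nu).
\end{equation}
We also set
$$\Lambda=\exp(\chi*\log\lambda),\qquad\omega(y)=\frac1n\int_K\Lambda\,\bar g_y,\qquad
\kappa(z,y)=\bar g(z-y)+\omega(y).$$
If $G$ is a function of $X$, then $G^{j,y}$ denotes its value after $x_j$ is replaced by $y\in K$.

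\begin{lemma}\label{cmp}
For $|I|\le k$ we have $c\lambda\le\lambda_I\le C\Lambda$, $W\le W_I\le CW$ and
\begin{equation}\label{c1}
\frac{W_I}W-1\le C\sum_{j\in I}\omega(x_j),\qquad
|\lambda_I(z)-\lambda(z)|\le C\Lambda(z)\sum_{j\in I}\kappa(z,x_j).
\end{equation}
Moreover $\Lambda^{j,y}\asymp\Lambda$ and
\begin{equation}\label{c2}
\Big|\log\frac{W^{j,y}}W\Big|\le C\big(\omega(x_j)+\omega(y)\big),\quad
|\lambda^{j,y}(z)-\lambda(z)|\le C\Lambda(z)\big(\kappa(z,x_j)+\kappa(z,y)\big).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{BM} gives $W\le W_I\le CW$, hence $\lambda_I\ge c\lambda$ and $W^{j,y}\asymp W_j\asymp W$.
As $\chi*g$ is bounded, we get $\Lambda^{j,y}\asymp\Lambda$, and (\ref{sub}) gives
$\lambda_I\le C\Lambda$. With $e_I=\exp(-\beta\sum_{j\in I}g_{x_j})$ we have
$$\lambda=\lambda_Ie_I\frac{W_I}W,\qquad1-\frac W{W_I}=\frac1n\int_K\lambda_I(1-e_I),\qquad
1-e_I\le C\sum_{j\in I}\bar g_{x_j}.$$
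This proves (\ref{c1}). Moving $x_j$ changes neither $\lambda_j$ nor $W_j$, so (\ref{c2}) follows by
applying (\ref{c1}) before and after the move.
\end{proof}

Resampling $x_j$ from its conditional law produces an exchangeable pair of configurations. In
particular, for $F\ge0$,
\begin{equation}\label{ex}
\EE\sum_jF(x_j,X)=\EE\,\frac1n\sum_j\int_KF(y,X^{j,y})\lambda_j(y)\,dy .
\end{equation}

\section{moments of the conditional density}

\begin{theorem}\label{mom}
For every $k\ge1$ and $x\in\RR^3$,
$$\|\Lambda(x)\|_k\le Cr(x)^{-2},\qquad\|1/\Lambda(x)\|_k\le Cr(x)^2 .$$
\end{theorem}

\begin{proof}
The functions $F_\pm=\frac1k\log\EE\Lambda^{\pm k}$ are smooth on $\RR^3$. By (\ref{poi}) and the
Cauchy--Schwarz inequality,
\begin{equation}\label{lap}
\Delta F_\pm\ge\pm\beta\Big(\frac{\EE[\Lambda^{\pm k}\,\chi*\mu]}{\EE\Lambda^{\pm k}}-\chi*\nu\Big).
\end{equation}
Since $\mu$ and $\nu$ have the same mass, $\log\Lambda$ has a limit at infinity, uniformly in $X$, equal to
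its mean over any large sphere. By H\"older's inequality $F_\pm(\infty)$ is at most the mean of $F_\pm$
over any large sphere. Hence $F_\pm$ attains its supremum, and this remains true after adding a
continuous function which is constant near infinity.

\emph{Positive moments.} Suppose $B(x,1)\subset K$. By (\ref{ex}), Lemma \ref{cmp} and Jensen's
inequality we have, at $x$,
$$\EE[\Lambda^k\,\chi*\mu]\ge c\,\EE[\Lambda^k\,\chi*\lambda]\ge c\,\EE\Lambda^{k+1}
\ge c\,(\EE\Lambda^k)^{1+1/k}.$$
So $\Delta F_+\ge ce^{F_+}-\beta\chi*\nu$ at such points. On $B(x,R)$ the function
$$v(y)=\log\frac{MR^2}{(R^2-|y-x|^2)^2}$$
satisfies $\Delta v\le12e^v/M$ and $e^v\ge M/R^2$, and is infinite on the boundary. If $d(x)\ge2$, take
$R=d(x)-1$, so that $\chi*\nu=0$ on the ball. For $M$ a large constant, comparison gives
$e^{F_+(x)}\le Cd(x)^{-2}$. Taking $R=1$ and using $\chi*\nu\le C_0$, we get in the same way
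$F_+(x)\le\log C$ whenever $B(x,2)\subset K$.

It remains to bound $m=\sup F_+$. By (\ref{lap}), $F_+$ is subharmonic at distance more than $1$ from
$K$, so $m$ is attained at a point $x_0$ within distance $1$ of $K$. A fraction at least
$\theta=1/10$ of the ball $B(x_0,10)$ consists of points $x$ with $B(x,2)\subset K$. Since
$\Delta F_+\ge-C_0\beta$ everywhere, either $m\le\log C$ or the mean value inequality gives
$$m\le C_0\beta+\theta\log C+(1-\theta)m .$$
This proves the first bound.

\emph{Negative moments.} We first construct a continuous function $P$, constant outside $K$, with
\begin{equation}\label{P}
e^P\asymp r^{-2},\qquad\Delta P+\beta\nu\ge c\,r^{-2}1_K .
\end{equation}
In case (W) extend $\tau$ by zero and put $P=-2\log(b+\tau)$. Then
$$\Delta P=\frac{2|\nabla\tau|^2+2(b+\tau)/L}{(b+\tau)^2}\,1_\Omega-\frac2b|\nabla\tau|\,dS ,$$
and (\ref{P}) follows from (\ref{tors}) for $b=C_0(1+1/\beta)$. In case (C) make the same construction
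for the $1$-neighbourhood of $\Omega$, for which (\ref{tors}) holds uniformly in $L$, and convolve with
$\chi$. The surface term becomes a density of size $O(1/b)$ supported in $K\setminus\Omega$, which is
absorbed by $\beta\nu/2$.

Let $F=F_-+\chi*P$ and let $|y-x|\le1$. For an absolute constant $a\in(0,1)$, the uniform probability
density on $B(y,2)$ can be written $a\chi(x-\cdot)+(1-a)\vartheta$ with $\vartheta$ a probability
density. By (\ref{sub}) and Jensen's inequality,
$$\lambda_j(y)\le C\Lambda(x)^aY^{1-a},\qquad Y=\int\lambda\,\vartheta .$$
All norms $\|Y\|_p$ are $O(r(x)^{-2})$ by the first part. H\"older's inequality now gives
$$\frac{\EE[\Lambda(x)^{-k}\lambda_j(y)]}{\EE\Lambda(x)^{-k}}
\le Ce^{-aF_-(x)}r(x)^{-2(1-a)}\le Ce^{-aF(x)}r(x)^{-2}.$$
Insert this in (\ref{lap}), using (\ref{ex}), $\Lambda^{j,y}\asymp\Lambda$ and (\ref{P}). The result is
$$\Delta F\ge\big(c-Ce^{-aF}\big)\,r^{-2}\,(\chi*1_K)\quad\text{on }\RR^3 .$$
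Suppose the bracket were positive at a maximum point of $F$. The strong maximum principle would make
$F$ constant, whereas $\Delta F>0$ inside $K$. Hence $F\le a^{-1}\log(C/c)$, which is the second bound.
\end{proof}

\begin{lemma}\label{sums}
Let $F(z,X)\ge0$ satisfy $F(z,X^{j,y})\le CF(z,X)$. Suppose that, for each $k$,
$\|F(z,X)\|_k\le C\bar F(z)$ on $K$. Then for $p\ge1$,
$$\Big\|\sum_jF(x_j,X)\Big\|_p\le C\int_K\bar Fr^{-2}+C\Big(\int_K\bar F^pr^{-2}\Big)^{1/p}.$$
\end{lemma}

\begin{proof}
By truncation we may assume $F$ bounded. Call the sum $T$. Then $T^{j,y}\le C(T+F(y,X))$. By (\ref{ex}),
Theorem \ref{mom} and H\"older's inequality,
$$\EE T^p\le C\,\EE\int_K\Lambda F\,(T+F)^{p-1}
\le C\|T\|_p^{p-1}\int_K\bar Fr^{-2}+C\int_K\bar F^pr^{-2}.\qedhere$$
\end{proof}

Theorem \ref{mom}, Lemma \ref{sums} and (\ref{mass}) give, for all $k$ and all $y,z\in K$,
\begin{equation}\label{small}
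\|\omega(y)\|_k\le\frac CL,\qquad\|\kappa(z,y)\|_k\le C\bar g(z-y),\qquad
\Big\|\frac1n\sum_j\kappa(z,x_j)\Big\|_k\le\frac CL .
\end{equation}
Here we used $\bar g(z-y)\ge c/L$. Put $\tilde\lambda=\frac1n\sum_j\lambda_j$. By (\ref{c1}) and
(\ref{small}),
\begin{equation}\label{til}
\rho=\EE\tilde\lambda,\qquad\|\tilde\lambda-\lambda\|_k\le Cr^{-2}/L\quad\text{on }K .
\end{equation}

\section{the Poisson--Boltzmann equation}

For a function $f$ on $K$ let
$$\xi(f)=\sum_jf(x_j)-\int_Kf\lambda,\qquad\tilde\xi(f)=\sum_jf(x_j)-\int_Kf\tilde\lambda .$$
By (\ref{til}),
\begin{equation}\label{xx}
\|\xi(f)-\tilde\xi(f)\|_k\le\frac CL\int_K|f|r^{-2}.
\end{equation}
Exchangeability gives two formulas for integration by parts:
\begin{align}
\EE[\tilde\xi(f)G]&=\EE\,\frac1n\sum_j\int_Kf(y)\,(G^{j,y}-G)\,\lambda_j(y)\,dy\label{ibp}\\
&=\EE\,\frac1{2n}\sum_j\int_K\big(f(y)-f(x_j)\big)(G^{j,y}-G)\,\lambda_j(y)\,dy .\label{ibp2}
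\end{align}
On $\overline D$ define
$$w=\log\lambda-u,\qquad\zeta(x)=-\beta\,\xi(\cG(x,\cdot)),\qquad t=\zeta-w ,$$
and let $\cN(w)=e^w-1-w\ge0$. By (\ref{poi}) and (\ref{i2}),
$$\Delta w=V(e^w-1)+\beta(\mu-\lambda),\qquad\Delta\zeta=V\zeta+\beta(\mu-\lambda)\quad\text{in }D .$$
Thus $\zeta$ is the linear response to the noise $\mu-\lambda$, and $t$ is the remainder. The
singularities of $\zeta$ and $w$ cancel. Almost surely $t\in C(\overline D)\cap W^{2,2}_{loc}(D)$, and
\begin{equation}\label{t}
\Delta t=V(\zeta+1-e^w),\qquad t=\cG[V\cN(w)]-\cP[w].
\end{equation}
By Newton's theorem $w=w_*-s$ on $\overline D$, where
$$w_*=\log\Lambda-u,\qquad0\le s(x)\le\beta\sum_{|x_j-x|<1}g(x-x_j).$$
Lemma \ref{V}, Theorem \ref{mom} and Lemma \ref{sums} show that for all $k$ and all $1\le p<3$,
\begin{equation}\label{ap}
\|e^{\pm w_*}\|_k\le C,\qquad\|e^w\|_k\le C,\qquad\|s\|_p\le Cd^{-2/p},\qquad\|w\|_p\le C .
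\end{equation}

\begin{lemma}\label{noise}
For $1\le p<3$ we have $\|\zeta\|_p\le Cd^{-1/2}$ in $D$.
\end{lemma}

\begin{proof}
Fix $x\in D$ and let $d=d(x)$. Write $\cG(x,\cdot)=f_0+f$, where $f_0$ is the restriction to $B(x,1)$.
Lemma \ref{sums} and Theorem \ref{mom} give $\|\xi(f_0)\|_p\le Cd^{-2/p}$. It remains to show that the
bounded variable $S=\xi(f)$ satisfies $\|S\|_4\le Cd^{-1/2}$.

We have $0\le f\le\bar g_x$. By (\ref{mp}), and by splitting along $\partial B(x,d/2)$ as in Lemma
\ref{green}(c),
\begin{equation}\label{f}
\int fr^{-2}\le C,\qquad\int f\bar g_xr^{-2}\le C/d,\qquad\int f^2\bar g_x^2r^{-2}\le C/d^2 .
\end{equation}
For $y\in K$ let $q(y)=f(y)+\int f(z)\Lambda(z)\kappa(z,y)\,dz$. By Lemma \ref{cmp}, $q$ changes by at most a
constant factor when one coordinate moves, and
$$|S^{j,y}-S|\le C\big(q(y)+q(x_j)\big).$$
Since $\bar g_y$ is superharmonic, (\ref{small}) and (\ref{mp}) give
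$$\|q(y)\|_k\le f(y)+C\cG[V\bar g_y](x)\le C\bar g_x(y).$$
Apply (\ref{ibp2}) with $G=S^3$. Use $|a^3-b^3|\le\frac32|a-b|(a^2+b^2)$, and use exchangeability once more
to replace $(S^{j,y})^2$ by $S^2$. This gives $\EE[\tilde\xi(f)S^3]\le C\,\EE[S^2B]$, where
$$B=\sum_j(fq)(x_j)+\int_Kfq\Lambda+\frac1n\sum_jf(x_j)\int_Kq\Lambda+\frac1n\sum_jq(x_j)\int_Kf\Lambda .$$
By Lemma \ref{sums}, (\ref{f}) and (\ref{mass}), the first two terms have $L^2$ norm $O(1/d)$ and the last two
have $L^2$ norm $O(1/L)$. Together with (\ref{xx}) we obtain
$$\|S\|_4^4\le Cd^{-1}\|S\|_4^2+CL^{-1}\|S\|_4^3 ,$$
and the lemma follows.
\end{proof}

Near $\partial D$ the function $w$ is of order one, so (\ref{t}) cannot be treated as a perturbation of a linear
equation. We use the monotonicity of the nonlinearity instead.

\begin{theorem}\label{stab}
For $1\le p<3$ and $\epsilon>0$ we have, in $D$,
$$\|w\|_p\le Cd^{-1/2+\epsilon},\qquad\|t\|_1\le Cd^{-1+\epsilon},\qquad\|t\|_2\le Cd^{-7/12+\epsilon}.$$
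\end{theorem}

\begin{proof}
By (\ref{t}), $t\ge-\cP[|w|]$. So the negative part of $t$ has $L^p$ norm $O(1/d)$, by Minkowski's inequality,
(\ref{ap}) and Lemma \ref{green}(a).

For the positive part, fix $x\in D$ and $\epsilon<1/2$, and set
$$R=d(x),\qquad T=\epsilon\log R,\qquad\Phi(t)=\int_0^{t_+}e^{\min(v,T)}\,dv .$$
The function $\Phi$ is convex, $t_+\le\Phi(t)\le e^Tt_+$, and $0\le\Phi'\le e^T$, where we take $\Phi'=0$ on
$(-\infty,0]$. Direct calculation gives
$$\Phi(t)-\Phi'(t)(1-e^{-t})\le e^T(t-T)_+ ,$$
the left side being zero for $t\le T$. Where $t>0$ we also have $|e^w-e^{-t}|\le|\zeta|(1+e^w)$, because
$w+t=\zeta$. Kato's inequality $\Delta\Phi(t)\ge\Phi'(t)\Delta t$ and (\ref{t}) therefore yield
$$H\Phi(t)\le e^TVJ,\qquad J=(t-T)_++|\zeta|(2+e^w).$$
Now
$$(t-T)_+\le|\zeta|+s+(-w_*-T)_+\le|\zeta|+s+R^{-1}e^{-w_*/\epsilon}.$$
By (\ref{ap}), Lemma \ref{noise} and H\"older's inequality, $\|J\|_p\le C(d^{-1/2}+R^{-1})$ throughout $D$. The
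maximum principle gives
$$t_+\le\Phi(t)\le R^\epsilon\big(\cP[|w|]+\cG[VJ]\big).$$
Taking $L^p$ norms at $x$ and using Lemma \ref{green}(a), we get $\|t_+(x)\|_p\le CR^{-1/2+\epsilon}$.

Thus $\|t\|_p$ and $\|w\|_p$ are $O(d^{-1/2+\epsilon})$. Since $\cN(w)\le w^2(1+e^w)$, it follows that
$\EE\cN(w)\le Cd^{-1+2\epsilon}$. Then (\ref{t}) and Lemma \ref{green}(a) give $\|t\|_1\le Cd^{-1+2\epsilon}$.
Finally $\|t\|_2\le\|t\|_1^{1/6}\|t\|_{5/2}^{5/6}$, and $\epsilon$ is arbitrary.
\end{proof}

\section{the density of outlying coordinates}

By (\ref{til}),
\begin{equation}\label{rho}
\rho=e^u\big(\EE e^w+O(1/L)\big)\quad\text{in }D.
\end{equation}
Since $|e^w-1|\le|w|(1+e^w)$, Theorem \ref{stab} already gives the Poisson--Boltzmann law in the form
\begin{equation}\label{first}
\beta\rho=V\big(1+O(d^{-1/4})\big).
\end{equation}
To go further we compute the mean of the nonlinear term.

\begin{lemma}\label{var}
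In $D$,
$$\EE\cN(w)=\frac{3\beta}{16\pi d}+O\big(d^{-21/20}+d^{-3/4}L^{-1/4}\big).$$
\end{lemma}

\begin{proof}
We have $|\cN(w)-w^2/2|\le C|w|^{5/2}(1+e^w)$ and $w^2=\zeta w-tw$. By Theorem \ref{stab} the two error terms have
expectations $O(d^{-5/4+\epsilon})$ and $O(d^{-13/12+\epsilon})$. Hence
$$\EE\cN(w)=\tfrac12\EE[\zeta w]+O(d^{-21/20}).$$
Fix $x\in D$ and let $f=\cG(x,\cdot)$, so that $\int fr^{-2}\le C$. By (\ref{xx}),
$$\EE[\zeta(x)w(x)]=-\beta\,\EE[\tilde\xi(f)w(x)]+O(1/L).$$
We apply (\ref{ibp}) with $G=w(x)$. By (\ref{c2}),
$$G^{j,y}-G=-\beta g(x-y)+\beta g(x-x_j)+O\big(\omega(x_j)+\omega(y)\big).$$
After averaging over $j$, all terms but the first have $L^2$ norm $O(1/L)$. This follows from (\ref{small}), and
from Lemma \ref{sums} and (\ref{mass}) for $g(x-x_j)$. As $\lambda_j\le C\Lambda$, these terms contribute $O(1/L)$
to (\ref{ibp}). As $\EE\lambda_j=\rho$, we are left with
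$$\EE[\zeta(x)w(x)]=\beta^2\,\cG[\rho\,g_x](x)+O(1/L).$$
By (\ref{first}) and Lemma \ref{green}(c), the main term is $\beta\,\cG[Vg_x](x)+O(d^{-5/4})$. Lemma \ref{self}
completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $\beta>0$ and assume Hypothesis \ref{hyp}. There is a constant $C$, depending only on $\beta,A,\Omega_1$ and
$K_1$, such that for all large $L$ and all $x\in\Omega$ with $d(x)>2$,
$$\Big|\,e^{-u(x)}\rho(x)-1+\frac\beta{8\pi}h(x)\log d(x)\Big|\le\frac C{d(x)} .$$
In particular
$$\rho=\frac2{\beta d^2}-\frac{\log d}{4\pi d^3}+O\Big(\frac1{d^3}+\frac1{dL}\Big).$$
\end{theorem}

\begin{proof}
Since $\EE\tilde\xi(f)=0$, (\ref{xx}) gives $\EE\zeta=O(1/L)$. Take expectations in (\ref{t}) and use Lemma \ref{var}
and Lemma \ref{green}(a), the latter with $\gamma=21/20$ and $\gamma=3/4$. We get
$$\EE w=-\frac{3\beta}{16\pi}\,\cG[V/d]+O(1/d).$$
By Lemma \ref{green}(b),
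\begin{equation}\label{mean}
\EE w=-\frac\beta{8\pi}\,h\log d+O(1/d).
\end{equation}
Now $\EE e^w=1+\EE w+\EE\cN(w)$ and $\EE\cN(w)=O(1/d)$. The first statement follows from (\ref{rho}). The second
follows from the first by Lemma \ref{V} and (\ref{h}).
\end{proof}

\section{fluctuations}

Let $V_1(x)=L^2V(Lx)$ for $x\in\Omega_1$. This function depends only on $\Omega_1$: it satisfies
$\Delta\log V_1=V_1$ and is infinite on the boundary.

\begin{theorem}\label{clt}
Let $\beta>0$, assume Hypothesis \ref{hyp}, and let $\varphi_1\in C_c^\infty(\Omega_1)$ be real. As $L\to\infty$,
$$S=\frac1{\sqrt L}\Big(\sum_j\varphi_1(x_j/L)-\frac L\beta\int\varphi_1V_1\Big)$$
converges in law to a centred Gaussian variable with variance
$$\Sigma^2=\frac1\beta\,\inf_{v\in C_c^\infty(\Omega_1)}\int_{\Omega_1}\Big(|\nabla v|^2+V_1(\varphi_1-v)^2\Big).$$
\end{theorem}

\begin{proof}
Let $\varphi=\varphi_1(\cdot/L)$. On its support $d\asymp L$, and $\int|\Delta\varphi|\le CL$. Put
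$$f=\cG[-\Delta\varphi]=\varphi-\cG[V\varphi].$$
By (\ref{mp}), $\int|f|r^{-2}\le CL$. By (\ref{poi}) and (\ref{i2}), $\beta\sqrt L\,S=\int w\,\Delta\varphi$, while
$\int\zeta\,\Delta\varphi=\beta\,\xi(f)$. Theorem \ref{stab} and (\ref{xx}) thus give
$$\|S-L^{-1/2}\tilde\xi(f)\|_1\le CL^{-1/2+\epsilon}.$$
Apply (\ref{ibp}) with $G=e^{i\alpha S}$, for $\alpha$ in a bounded real interval. Here
$$G^{j,y}-G=i\alpha L^{-1/2}\big(\varphi(y)-\varphi(x_j)\big)G+O(1/L),$$
and $\|\frac1n\sum_j|\varphi(x_j)|\|_2\le CL/n$ by Lemma \ref{sums}. Hence
$$\EE[Se^{i\alpha S}]=\frac{i\alpha}L\,\EE\Big[e^{i\alpha S}\int f\varphi\,\tilde\lambda\Big]+o(1)
=\frac{i\alpha}{\beta L}\Big(\int f\varphi V\Big)\EE e^{i\alpha S}+o(1).$$
The last step holds because $\|e^{-u}\tilde\lambda-1\|_1\to0$ uniformly on the support of $\varphi$. By Dirichlet's
principle,
$$\int f\varphi V=\min_{v\in H_0^1(D)}\int\Big(|\nabla v|^2+V(\varphi-v)^2\Big).$$
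The domains $D/L$ increase to $\Omega_1$, so this is $\beta L(\Sigma^2+o(1))$. The characteristic function $m$ of $S$
therefore satisfies $m'(\alpha)=-\Sigma^2\alpha\,m(\alpha)+o(1)$ locally uniformly, and converges to
$e^{-\Sigma^2\alpha^2/2}$.
\end{proof}

Let $\rho_k$ be the $k$-point correlation function, that is, $n!/(n-k)!$ times the density of the law of
$(x_1,\dots,x_k)$.

\begin{theorem}\label{poisson}
Let $\beta>0$ and assume Hypothesis \ref{hyp}. For every $k$ and $\epsilon>0$, uniformly for distinct
$y_1,\dots,y_k\in D$,
$$\rho_k(y_1,\dots,y_k)=\prod_ie^{u(y_i)}\prod_{i<l}e^{-\beta g(y_i-y_l)}\,
\Big(1+O\Big(\sum_id(y_i)^{-1+\epsilon}\Big)\Big).$$
\end{theorem}

\begin{proof}
Let $I=\{1,\dots,k\}$. The conditional density of $(x_1,\dots,x_k)$ given the other coordinates is
$$\Theta^{-1}\prod_i\frac{\lambda_I(y_i)}n\prod_{i<l}e^{-\beta g(y_i-y_l)},$$
where $\Theta\le1$ is a normalizing factor. Integrating out one variable at a time and using Lemma \ref{BM} shows that
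$\Theta\ge c$. Also $1-\Theta\le\frac Cn\int_K\Lambda\omega$, which is $O(1/L)$ in every $L^p$ by (\ref{mass}) and
(\ref{small}). By Lemma \ref{cmp},
$$\Big|\Theta^{-1}\prod_i\lambda_I(y_i)-\prod_i\lambda(y_i)\Big|
\le C\Big(1-\Theta+\sum_{i,j\le k}\kappa(y_i,x_j)\Big)\prod_i\Lambda(y_i).$$
Since $\Lambda$ is a symmetric function of $X$, under the expectation each $\kappa(y_i,x_j)$ may be replaced by its
average over $j\le n$. By (\ref{small}), the last factor in the statement therefore equals $\EE e^Y+O(1/L)$, where
$Y=\sum_iw(y_i)$. Finally $0\le e^Y-1-Y\le Y^2(1+e^Y)$, and we conclude by (\ref{mean}), (\ref{ap}) and Theorem
\ref{stab}.
\end{proof}

Suppose $d(x)\to\infty$ as $L\to\infty$, and view the configuration around $x$ on the scale
$e^{-u(x)/3}\asymp d(x)^{2/3}$. Lemma \ref{V} and the interior gradient estimate give $|\nabla u|\le C/d$. By Theorem
\ref{poisson} all rescaled correlation functions are locally bounded and tend to $1$ at distinct points. So the
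rescaled configuration converges to the Poisson process of intensity one.

\begin{remark}\label{rem}
For $\beta\ge1$ the constant in Theorem \ref{main} is at most $e^{C_0\beta}$. Indeed, section 2 does not involve
$\beta$. In sections 3 and 4 every constant that is exponentiated is either at most $C_0\beta$ or a fixed multiple of
the logarithm of an earlier constant. All other steps use finitely many sums, products and fixed powers. The
Poisson--Boltzmann law thus holds beyond a distance $e^{C_0\beta}$ from the boundary.

The small parameter in sections 5--7 is the interaction $\beta g$ of two charges a distance $d$ apart. In the plane the
interaction is scale invariant and there is no such parameter. Our argument gives no information on planar outliers at
fixed $\beta$.
\end{remark}

\end{document}
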